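\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\bbZ}{\mathbf{Z}}
\newcommand{\bbN}{\mathbf{N}}
\newcommand{\bbP}{\mathbf{P}}
\newcommand{\bbE}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}

\title{\large\textbf{GROWTH OF GROUPS UNDER SHANNON ORBIT EQUIVALENCE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every countably infinite amenable group is orbit equivalent to $\bbZ$. This paper asks when the equivalence can be chosen so that both of its cocycles have finite Shannon entropy. That condition puts no bound on the word lengths of the cocycles, so the known obstructions from quantitative orbit equivalence do not apply to it.

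The main result is that a finitely generated group which is Shannon orbit equivalent to a virtually nilpotent group has subexponential growth. It follows that an infinite finitely generated linear or elementary amenable group is Shannon orbit equivalent to $\bbZ$ if and only if it is virtually nilpotent. A second obstruction, in terms of the isoperimetric profile, shows that subexponential growth is not sufficient in general. We also show that Shannon orbit equivalence is not a transitive relation between amenable groups. The proof of the main result rests on an entropy estimate for products of arbitrarily dependent random elements of a nilpotent group.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ and $H$ be countably infinite groups. Suppose that they have free measure-preserving actions $T$ and $S$ on one standard probability space $(X,\mu)$, and that these actions have the same orbits almost everywhere. Then the equations
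\[T^gx=S^{\alpha(g,x)}x\quad\hbox{and}\quad S^hx=T^{\beta(h,x)}x\]
define cocycles $\alpha:G\times X\to H$ and $\beta:H\times X\to G$. Following Kerr and Li~\cite{KL21}, we call this a \textbf{Shannon orbit equivalence} if each of the countably-valued functions $\alpha(g,\cdot)$ and $\beta(h,\cdot)$ has finite Shannon entropy. The groups themselves are \textbf{Shannon orbit equivalent} if some such pair of actions exists.

Without the entropy condition, a theorem of Ornstein and Weiss~\cite{OW80} makes all countably infinite amenable groups equivalent to $\bbZ$. The condition was introduced because of its consequences for actions. Austin~\cite{Aus16} proved that Kolmogorov--Sinai entropy is an invariant of integrable orbit equivalence for finitely generated amenable groups, and Kerr and Li~\cite{KL21,KL24} obtained invariance theorems under the weaker Shannon condition.

For the groups themselves, the known results point towards flexibility. Delabie, Koivisto, Le Ma\^itre and Tessera~\cite{DKLT22} constructed orbit equivalences with explicit tail bounds, and these show in particular that the groups $\bbZ^d$, $d\geq 1$, are all Shannon orbit equivalent. They also proved that moment conditions on the lengths of the cocycles impose inequalities between isoperimetric profiles. See~\cite{CD26} for recent work on quantitative orbit equivalence of amenable groups. However, the entropy of a cocycle is unchanged when its values are renamed, so it implies no moment condition at all. This leaves the question of which amenable groups are Shannon orbit equivalent to $\bbZ$, and in particular whether all of them are.

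\subsection{Two obstructions}

If $G$ is finitely generated, we fix a finite symmetric generating set $\Sigma$ containing the identity and write $B_G(n):=\Sigma^n$. The group has \textbf{subexponential growth} if $\log|B_G(n)|=o(n)$.

\vspace{7pt}

\noindent\textbf{Theorem A}\quad\emph{If a finitely generated group is Shannon orbit equivalent to a virtually nilpotent group, then it has subexponential growth.}

\vspace{7pt}

The converse fails, because of a second obstruction. Define the \textbf{isoperimetric profile} of $G$ to be the non-increasing function
\[I_G(v):=\min\Big\{\sum_{s\in\Sigma}\frac{|sK\triangle K|}{|K|}:\ K\subseteq G,\ 1\leq |K|\leq v\Big\}.\]

\noindent\textbf{Theorem B}\quad\emph{If a finitely generated group $G$ is Shannon orbit equivalent to a virtually nilpotent group, then
\[\sum_{k\geq 1}I_G\big(2^{2^k}\big)<\infty.\]
Consequently, there is a group of intermediate growth which is not Shannon orbit equivalent to any virtually nilpotent group.}

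\vspace{7pt}

Both proofs use only the cocycle $\alpha$, and only the facts that it has finite entropy and is injective along orbits.

\subsection{Classification and failure of transitivity}

A stronger condition of the same form is sufficient. The next result is a version of the F\o lner tiling construction from~\cite{DKLT22} which does not require exact tilings.

\vspace{7pt}

\noindent\textbf{Theorem C}\quad\emph{If $G$ is infinite and finitely generated and
\[\sum_{k\geq 1}I_G(2^k)<\infty,\]
then $G$ is Shannon orbit equivalent to $\bbZ$. This applies whenever $\log|B_G(n)|=O(n^\gamma)$ for some $\gamma<1/2$.}

\vspace{7pt}

Together with Theorem A, this answers the question for two large classes of groups.

\vspace{7pt}

\noindent\textbf{Corollary D}\quad\emph{Let $G$ be an infinite finitely generated group which is either linear over a field or elementary amenable. The following are equivalent:
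\begin{itemize}
\item[(i)] $G$ is Shannon orbit equivalent to $\bbZ$;
\item[(ii)] $G$ is Shannon orbit equivalent to some virtually nilpotent group;
\item[(iii)] $G$ is virtually nilpotent.
\end{itemize}}

We do not obtain a classification of all finitely generated groups. There is a gap between Theorems B and C, and the first Grigorchuk group remains undecided. By Theorem C, extending Corollary D to all finitely generated groups would prove Grigorchuk's gap conjecture for every exponent below $1/2$: see~\cite{Gri14}.

Finite entropy need not pass to a composition of cocycles, so it is not clear from the definition that Shannon orbit equivalence is transitive. Theorem A shows that transitivity fails even when the actions may be chosen freely at each step.

\vspace{7pt}

\noindent\textbf{Theorem E}\quad\emph{There is a countable locally finite group which is Shannon orbit equivalent both to $\bbZ$ and to the lamplighter group $(\bbZ/2)\wr\bbZ$. The last two groups are not Shannon orbit equivalent to each other.}

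\vspace{7pt}

Section~\ref{sec:products} proves the entropy estimate for dependent products and deduces Theorem A. Theorem B is proved in Section~\ref{sec:iso}. Section~\ref{sec:constr} contains the constructions needed for Theorem C, Corollary D and Theorem E.

\section{Background from ergodic theory}

\subsection{Entropy}

The Shannon entropy of a countably-valued random variable $\xi$ is denoted by $\rmH(\xi)$. It is subadditive, and it does not increase under applying a function or under conditioning. We often use the following consequence of the chain rule: if $\xi$ can take at most $m(z)$ values on the event $\{\zeta=z\}$, then
\begin{equation}\label{eq:count}
\rmH(\xi)\leq\rmH(\zeta)+\bbE\log m(\zeta).
\end{equation}

A positive-integer-valued random variable $N$ of finite mean has finite entropy, by comparison with a geometric distribution. Therefore, if $A_1,A_2,\dots$ are finite sets and $\xi\in A_N$ almost surely, then
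\begin{equation}\label{eq:levels}
\bbE\big(N+\log|A_N|\big)<\infty\quad\Longrightarrow\quad\rmH(\xi)<\infty.
\end{equation}

\subsection{Cocycles and finite subrelations}

Let $\alpha$ be the cocycle of an orbit equivalence, and put $\alpha^g:=\alpha(g,\cdot)$. The identity
\[\alpha(gk,x)=\alpha(g,T^kx)\alpha(k,x)\]
gives $\rmH(\alpha^{gk})\leq\rmH(\alpha^g)+\rmH(\alpha^k)$ and $\rmH(\alpha^{g^{-1}})=\rmH(\alpha^g)$. So finiteness of entropy need only be checked on a generating set. Since $T$ is free, the map $g\mapsto\alpha(g,x)$ is injective for almost every $x$.

We write $\R_T$ for the orbit relation of $T$. If a measure-preserving Borel equivalence relation has finite classes, then replacing a non-negative function by its averages over the classes does not change its integral.

\section{Entropy of products in nilpotent groups}\label{sec:products}

\subsection{Entropy-tight families}

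Let $\xi$ take values in a countable set $A$, and let $D\subseteq A$. We write $\xi^D$ for the random variable which equals $\xi$ when $\xi\notin D$, and equals a new symbol $\ast$ otherwise. Its entropy is the entropy of a partial observable in the sense of~\cite[Section 2]{Aus16}.

\begin{dfn}
A set $\cP$ of probability distributions on $A$ is \textbf{entropy-tight} if for every $\eps>0$ there is a finite nonempty $D\subseteq A$ such that
\[\bbP(\xi\notin D)<\eps\quad\hbox{and}\quad\rmH(\xi^D)<\eps\]
whenever the law of $\xi$ belongs to $\cP$.
\end{dfn}

Neither quantity increases when $D$ is enlarged. By~(\ref{eq:count}) we have $\rmH(\xi)\leq\rmH(\xi^D)+\log|D|$, so entropy is bounded on any entropy-tight set.

\begin{lem}\label{lem:tight}
The following sets of distributions are entropy-tight:
\begin{itemize}
\item[(i)] a single distribution of finite entropy, and the set of all distributions on a finite set;
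\item[(ii)] the image of an entropy-tight set under a fixed map between countable sets;
\item[(iii)] the set of all couplings of a member of $\cP_1$ with a member of $\cP_2$, where $\cP_1$ and $\cP_2$ are entropy-tight.
\end{itemize}
\end{lem}

\begin{proof}
If $\xi$ has law $p$ and finite entropy, then
\[\rmH(\xi^D)=-p(D)\log p(D)-\sum_{a\notin D}p(a)\log p(a),\]
which tends to $0$ as $D$ increases to $A$. When $A$ is finite we may take $D=A$. This proves (i). Part (ii) holds because $f(\xi)^{f(D)}$ is a function of $\xi^D$ for any map $f$, and $f(\xi)\notin f(D)$ implies $\xi\notin D$.

For (iii), let $(\xi_1,\xi_2)$ be any such coupling. Choose sets $D_i$ which work for $\cP_i$ with tolerance $\eps/4$. Next choose $0<\delta<\min(\eps,1/2)$ so small that
\[\rmH(\delta,1-\delta)+\delta\log(|D_1||D_2|)<\eps/2,\]
and then sets $D_i'$ which work for $\cP_i$ with tolerance $\delta/2$. Let $D:=D_1'\times D_2'$. The event $E:=\{(\xi_1,\xi_2)\notin D\}$ has probability less than $\delta$.

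Condition on $1_E$, $\xi_1^{D_1}$ and $\xi_2^{D_2}$. Off $E$, the variable $(\xi_1,\xi_2)^D$ equals $\ast$. On $E$ it has at most $|D_1||D_2|$ possible values. So~(\ref{eq:count}) gives
\[\rmH\big((\xi_1,\xi_2)^D\big)\leq\rmH(\delta,1-\delta)+\eps/2+\delta\log(|D_1||D_2|)<\eps.\qedhere\]
\end{proof}

\subsection{Products of dependent elements}

If $\cP$ is a set of distributions on a countable group $H$, let
\[\Psi_\cP(n):=\sup\rmH(\xi_n\cdots\xi_1).\]
The supremum runs over all jointly distributed $\xi_1,\dots,\xi_n$ whose individual laws belong to $\cP$. No independence or stationarity is assumed.

\begin{prop}\label{prop:products}
If $H$ is virtually nilpotent and $\cP$ is entropy-tight, then $\Psi_\cP(n)=o(n)$.
\end{prop}

For independent and identically distributed factors, this is the classical vanishing of the asymptotic entropy of random walks on these groups: see~\cite{KV83}. Commutativity of the target group is also what Kerr and Li use to control Shannon cocycles in~\cite{KL24}.

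\begin{proof}
\emph{Step 1: Abelian groups.}\quad Fix $\eps>0$ and let $D$ be given by entropy-tightness. Once $\xi_1^D,\dots,\xi_n^D$ are known, the product depends only on the number of occurrences of each element of $D$. Hence~(\ref{eq:count}) gives
\[\Psi_\cP(n)\leq\eps n+|D|\log(n+1).\]
Since $\eps$ is arbitrary, this proves the Abelian case.

\vspace{7pt}

\emph{Step 2: nilpotent groups.}\quad We use induction on the nilpotency class. Let $Z$ be the centre of $H$, write a bar for images in $H/Z$, and fix a set-theoretic section $\sigma:H/Z\to H$. Given $\eps>0$, Lemma~\ref{lem:tight}(ii) and the inductive hypothesis provide $\ell$ such that $\Psi_{\overline{\cP}}(\ell)\leq\eps\ell$.

Write $n=m\ell+r$ with $0\leq r<\ell$, and for $1\leq j\leq m$ put
\[\zeta_j:=\xi_{j\ell}\cdots\xi_{(j-1)\ell+1}\quad\hbox{and}\quad z_j:=\sigma(\overline{\zeta}_j)^{-1}\zeta_j\in Z.\]
Each $z_j$ is the same function of $\ell$ variables whose laws lie in $\cP$. By Lemma~\ref{lem:tight}, its law lies in an entropy-tight set $\cQ$ of distributions on $Z$ which depends only on $\cP$, $\ell$ and $\sigma$. Since the $z_j$ are central,
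\[\zeta_m\cdots\zeta_1=\sigma(\overline{\zeta}_m)\cdots\sigma(\overline{\zeta}_1)\cdot(z_m\cdots z_1).\]
Each $\overline{\zeta}_j$ has entropy at most $\eps\ell$. If $M$ bounds the entropies of the members of $\cP$, it follows that
\[\Psi_\cP(n)\leq m\eps\ell+\Psi_\cQ(m)+\ell M.\]
Step 1 applies to $\cQ$, so $\limsup_n\Psi_\cP(n)/n\leq\eps$.

\vspace{7pt}

\emph{Step 3: finite extensions.}\quad Let $H_0\leq H$ be nilpotent and of finite index, and let $U$ be a set of representatives for its left cosets which contains the identity. Let $u_i\in U$ represent $\xi_i\cdots\xi_1H_0$, with $u_0=e$, and put $\eta_i:=u_i^{-1}\xi_iu_{i-1}\in H_0$. Then
\begin{equation}\label{eq:Schreier}
\xi_n\cdots\xi_1=u_n\cdot\eta_n\cdots\eta_1.
\end{equation}
Each $\eta_i$ is the same function of the pair $(\xi_i,u_{i-1})$. By Lemma~\ref{lem:tight}, its law lies in a fixed entropy-tight set $\cP_0$ on $H_0$. Therefore $\Psi_\cP(n)\leq\log|U|+\Psi_{\cP_0}(n)=o(n)$.
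\end{proof}

\begin{rmk}
Among finitely generated groups, the conclusion characterizes virtual nilpotence. Frisch, Hartman, Tamuz and Vahidi Ferdowsi~\cite{FHTV19} showed that every other finitely generated group carries a distribution of finite entropy with non-trivial Poisson boundary. By~\cite{KV83}, the entropies of its convolution powers grow linearly.
\end{rmk}

\begin{proof}[Proof of Theorem A]
Let $\alpha:G\times X\to H$ be the cocycle of a Shannon orbit equivalence, with $H$ virtually nilpotent. Fix $n$, and for each element of $B_G(n)$ fix an expression as a product of exactly $n$ elements of $\Sigma$. Choose $g=s_n\cdots s_1$ uniformly at random from $B_G(n)$, and independently choose $x$ with law $\mu$. Put
\[x_i:=T^{s_i\cdots s_1}x\quad\hbox{and}\quad\xi_i:=\alpha(s_i,x_{i-1}),\]
where $x_0:=x$. Then $\alpha(g,x)=\xi_n\cdots\xi_1$.

Each $x_i$ has law $\mu$, because $T$ preserves $\mu$ and $x$ is independent of $g$. So the tuple $(\alpha(s,x_{i-1}))_{s\in\Sigma}$ has a fixed law of finite entropy. The variable $\xi_i$ is a fixed function of this tuple and of $s_i\in\Sigma$. By Lemma~\ref{lem:tight}, there is one entropy-tight set $\cP$ which contains the law of $\xi_i$ for all $i$ and $n$.

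For almost every $x$ the map $\alpha(\cdot,x)$ is injective. Conditionally on $x$, the variable $\alpha(g,x)$ is therefore uniform on a set of size $|B_G(n)|$. Hence
\[\log|B_G(n)|=\rmH\big(\alpha(g,x)\,\big|\,x\big)\leq\rmH(\alpha(g,x))\leq\Psi_\cP(n),\]
and this is $o(n)$ by Proposition~\ref{prop:products}.
\end{proof}

\section{Isoperimetric profiles}\label{sec:iso}

The frequent values of a Shannon cocycle may be very long, but there are not many of them. So we need F\o lner sets in $H$ whose size is controlled by the number of translating elements alone.

\begin{lem}\label{lem:uniform}
If $H$ is virtually nilpotent, then there is a constant $C$ with the following property. For every integer $m\geq 2$ and every $D\subseteq H$ with $|D|\leq m$, there is a nonempty $Q\subseteq H$ such that
\[|Q|\leq\exp(m^C)\quad\hbox{and}\quad|dQ\triangle Q|\leq\frac{2}{m}|Q|\quad\forall d\in D.\]
\end{lem}

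\begin{proof}
Let $H_0\leq H$ have finite index $k$ and be nilpotent of class at most $c$, where $c\geq 1$. Put $Q_r:=(D\cup\{e\})^r$. As in~(\ref{eq:Schreier}), every element of $Q_r$ is a coset representative multiplied by a positive word of length $r$ in a fixed list of $p\leq k(m+1)$ elements of $H_0$.

We count the values of these words using Magnus's embedding~\cite[Chapter 5]{MKS66}. The substitution $y_j\mapsto 1+Y_j$ embeds the free nilpotent group of class $c$ on $y_1,\dots,y_p$ into the ring of integer polynomials in non-commuting variables $Y_1,\dots,Y_p$, truncated above degree $c$. There are at most $cp^c$ non-constant monomials. In the image of a positive word of length $r\geq 1$, each has a coefficient between $0$ and $r^c$. Thus $|Q_r|\leq k(r^c+1)^{cp^c}$, and so
\begin{equation}\label{eq:balls}
\log|Q_r|\leq C_1m^c\log(r+1)\quad\forall r\geq 1,
\end{equation}
where $C_1$ depends only on $H$.

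Choose an integer $C_2$, also depending only on $H$, such that $R:=m^{C_2}$ satisfies
\[\frac{R}{2m}>C_1m^c\log(R+1)\quad\forall m\geq 2.\]
Since $\log(1+1/m)\geq 1/(2m)$, the bound~(\ref{eq:balls}) implies that $|Q_{r+1}|\leq(1+1/m)|Q_r|$ for some $0\leq r<R$. Take $Q:=Q_r$. For $d\in D$ we have $Q\cup dQ\subseteq Q_{r+1}$, and hence
\[|dQ\triangle Q|=2|dQ\setminus Q|\leq 2|Q|/m.\]
Finally, $\log|Q|\leq\log|Q_R|\leq R$, so $C:=C_2$ suffices.
\end{proof}

The next lemma pulls F\o lner sets back through a cocycle. It is a simple case of the induction argument used in~\cite{DKLT22} to compare isoperimetric profiles.

\begin{lem}\label{lem:transfer}
If $\alpha:G\times X\to H$ is the cocycle of an orbit equivalence and $Q\subseteq H$ is finite and nonempty, then
\[I_G(|Q|)\leq\sum_{s\in\Sigma}\int\frac{|\alpha(s,x)Q\triangle Q|}{|Q|}\,\mu(dx).\]
\end{lem}

\begin{proof}
The formula $\widehat T^g(x,h):=(T^gx,\alpha(g,x)h)$ defines a free action of $G$ on $X\times H$ which preserves the product $\widehat\mu$ of $\mu$ and counting measure. Let $W:=X\times Q$. For $w=(x,h)\in W$, put
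\[K(w):=\{g\in G:\ \widehat T^gw\in W\}=\{g\in G:\ \alpha(g,x)h\in Q\}.\]
This set contains $e$, and it has at most $|Q|$ elements because $\alpha(\cdot,x)$ is injective. So the restriction of $\R_{\widehat T}$ to $W$ has finite classes.

Let $b(w)$ be the number of $s\in\Sigma$ for which $\widehat T^sw\notin W$. The average of $b$ over the class of $w$ is
\[\sum_{s\in\Sigma}\frac{|sK(w)\setminus K(w)|}{|K(w)|}\geq\frac12I_G(|Q|).\]
Integrating over $W$, we obtain
\[\frac12I_G(|Q|)\cdot|Q|\leq\int_Wb\,d\widehat\mu=\sum_{s\in\Sigma}\int|\alpha(s,x)Q\setminus Q|\,\mu(dx).\]
Since $|aQ\triangle Q|=2|aQ\setminus Q|$ for every $a\in H$, this is the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $p_s$ be the law of $\alpha^s$, and for $k\geq 1$ put
\[D_k:=\{a\in H:\ p_s(a)\geq 2^{-k}\ \hbox{for some}\ s\in\Sigma\}.\]
This set has at most $m_k:=|\Sigma|2^k$ elements. For each $s\in\Sigma$,
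\begin{equation}\label{eq:tails}
\sum_{k\geq 1}p_s(H\setminus D_k)\leq\sum_{a\in H}p_s(a)\cdot\big|\{k\geq 1:\ p_s(a)<2^{-k}\}\big|\leq\frac{\rmH(\alpha^s)}{\log 2},
\end{equation}
where terms with $p_s(a)=0$ are omitted.

Apply Lemma~\ref{lem:uniform} to $D_k$, and insert the resulting set $Q$ into Lemma~\ref{lem:transfer}. The integrand is at most $2/m_k$ when $\alpha(s,x)\in D_k$, and at most $2$ otherwise. So
\[I_G\big(\exp(m_k^C)\big)\leq 2^{1-k}+2\sum_{s\in\Sigma}p_s(H\setminus D_k),\]
which is summable in $k$ by~(\ref{eq:tails}). There is an integer $C'$ such that $\exp(m_k^C)\leq 2^{2^{C'k}}$ for all $k\geq 1$. Thus the non-increasing sequence $I_G(2^{2^j})$ is summable along the multiples of $C'$, and hence it is summable.

For the last assertion we use a theorem of Erschler~\cite{Ers06}. Given any increasing function $f:\bbN\to\bbN$, it provides a finitely generated group of intermediate growth whose F\o lner function is at least $f(n)$ for all large $n$. Here the F\o lner function at $n$ is the least size of a nonempty finite set in which at most a fraction $1/n$ of the points have a neighbour outside the set. Taking $f(n):=2^{2^n}+1$ gives a group with $I_G(2^{2^n})>1/n$ for all large $n$, so its series diverges.
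\end{proof}

\section{Constructing Shannon orbit equivalences}\label{sec:constr}

\subsection{Ordering the orbits}

We use the following standard construction from the theory of hyperfinite equivalence relations.

\begin{lem}\label{lem:order}
Let $T$ be a free measure-preserving action of a countably infinite group on $(X,\mu)$. Suppose that $\R_T$ is, modulo null sets, the union of Borel subrelations $\R_1\subseteq\R_2\subseteq\cdots$ with finite classes. Then there is a measure-preserving transformation $S$ with the same orbits as $T$ such that every $\R_n$-class is an interval in an $S$-orbit. Moreover,
\begin{equation}\label{eq:last}
\mu\{x:\ (x,Sx)\notin\R_n\}=\int\frac{1}{|[x]_{\R_n}|}\,\mu(dx).
\end{equation}
\end{lem}

\begin{proof}
Order each $\R_1$-class using a Borel linear order on $X$. Recursively, order each $\R_{n+1}$-class by concatenating its $\R_n$-classes in a Borel manner, keeping the order already chosen within each.

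The set of last points of $\R_n$-classes has measure equal to the right-hand side of~(\ref{eq:last}), and so does the set of first points. This measure tends to $0$ because the orbits are infinite. After removing an invariant null set, every point therefore has an immediate successor and an immediate predecessor. Let $S$ be the successor map. Any two points of a $T$-orbit lie in one finite class, so they lie in one $S$-orbit. Finally, $S$ preserves $\mu$ because it is a Borel bijection whose graph lies in $\R_T$.
\end{proof}

\begin{proof}[Proof of Theorem C]
\emph{Step 1.}\quad Let $v_k:=2^{2^k}$, and choose $K_k\subseteq G$ attaining the minimum in $I_G(v_k)$. Let $T$ be the Bernoulli action with base space $[0,1]^{\bbN}$ and product Lebesgue measure. It has functions $u_k:X\to[0,1]$ such that, for each $k$, the variables $u_k(T^gx)$, $g\in G$, are independent and uniform.

We form partitions by the usual device of choosing a smallest label. Let $\pi_k(x)$ be the point of $\{T^gx:\ g\in K_k^{-1}\}$ at which $u_k$ is least. The fibre of $\pi_k$ over $y$ is contained in $\{T^gy:\ g\in K_k\}$. For $s\in\Sigma$, we have $\pi_k(x)=\pi_k(T^sx)$ whenever the least label indexed by $K_k^{-1}\cup K_k^{-1}s$ is indexed by an element of the intersection. Since $\Sigma$ is symmetric, it follows that
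\[\sum_{s\in\Sigma}\mu\{x:\ \pi_k(x)\neq\pi_k(T^sx)\}\leq\sum_{s\in\Sigma}\frac{|K_k^{-1}\triangle K_k^{-1}s|}{|K_k|}=I_G(v_k).\]

Let $\R_n$ consist of the pairs $(x,y)$ such that $\pi_k(x)=\pi_k(y)$ for all $k\geq n$. These relations increase, the classes of $\R_n$ have size at most $v_n$, and
\begin{equation}\label{eq:boundary}
\sum_{s\in\Sigma}\mu\{x:\ (x,T^sx)\notin\R_n\}\leq\delta_n:=\sum_{k\geq n}I_G(v_k).
\end{equation}
By Cauchy condensation, our hypothesis gives $\sum_k2^kI_G(v_k)<\infty$. Hence
\begin{equation}\label{eq:delta}
\sum_{n\geq 1}2^n\delta_n<\infty.
\end{equation}
In particular, the relations $\R_n$ exhaust $\R_T$ modulo null sets. Let $S$ be given by Lemma~\ref{lem:order}, and let $\alpha$ and $\beta$ be the resulting cocycles.

\vspace{7pt}

\emph{Step 2.}\quad Fix $s\in\Sigma$, and let $N(x)$ be the least $n$ such that $(x,T^sx)\in\R_n$. Then $\mu\{N>n\}\leq\delta_n$, so $\bbE 2^N<\infty$ by~(\ref{eq:delta}). Since the $\R_n$-classes are intervals for $S$, we have $|\alpha(s,x)|<v_{N(x)}$. Now~(\ref{eq:levels}) shows that $\alpha^s$ has finite entropy.

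For the reverse cocycle, let $N'(x)$ be the least $n$ such that $(x,Sx)\in\R_n$. Since $G$ is infinite, every $\R_n$-class contains a point $y$ such that $T^sy$ lies outside the class for some $s\in\Sigma$. Therefore~(\ref{eq:last}) and~(\ref{eq:boundary}) give $\mu\{N'>n\}\leq\delta_n$, and again $\bbE 2^{N'}<\infty$. If $N'(x)=n$, then $\pi_n(x)=\pi_n(Sx)$, and so $\beta(1,x)\in K_nK_n^{-1}$. This set has at most $v_n^2$ elements, so~(\ref{eq:levels}) shows that $\beta(1,\cdot)$ has finite entropy too.

\vspace{7pt}

\emph{Step 3.}\quad Finally, suppose that $\log|B_G(R)|\leq CR^\gamma$ for all $R\geq 1$, where we may assume $0<\gamma<1/2$. For each $R$ there is some $r<R$ such that
\[|B_G(r+1)|\leq\exp(CR^{\gamma-1})|B_G(r)|.\]
Using this ball in the definition of $I_G$ gives $I_G(\exp(CR^\gamma))=O(R^{\gamma-1})$. Hence $I_G(2^k)=O(k^{-(1-\gamma)/\gamma})$, which is summable.
\end{proof}

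\begin{proof}[Proof of Corollary D]
A finitely generated virtually nilpotent group has polynomial growth, so (iii) implies (i) by Theorem C. Clearly (i) implies (ii). If (ii) holds, then $G$ has subexponential growth by Theorem A. A finitely generated group of subexponential growth is virtually nilpotent if it is linear, by the theorems of Tits~\cite{Tit72}, Milnor~\cite{Mil68} and Wolf~\cite{Wol68}. The same holds if it is elementary amenable, by a theorem of Chou~\cite{Cho80}.
\end{proof}

\subsection{A locally finite intermediate group}

\begin{proof}[Proof of Theorem E]
Let $L:=\bigoplus_{i\geq 1}\bbZ/2$, with basis $e_1,e_2,\dots$, and let $\Lambda:=(\bbZ/2)\wr L$. This is the increasing union of the finite groups $\Lambda_n:=(\bbZ/2)\wr\langle e_1,\dots,e_n\rangle$, which have order $2^{2^n+n}$.

\vspace{7pt}

\emph{Step 1.}\quad Take any free probability-preserving action of $\Lambda$, and apply Lemma~\ref{lem:order} to the orbit relations of the subgroups $\Lambda_n$. For $g\in\Lambda_n$, the integer $\alpha(g,x)$ has absolute value less than $|\Lambda_n|$, so $\alpha^g$ has finite entropy. By~(\ref{eq:last}), the element $\beta(1,x)$ lies outside $\Lambda_n$ with probability $1/|\Lambda_n|$. Since
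\[\sum_{n\geq 1}\frac{n+1+\log|\Lambda_{n+1}|}{|\Lambda_n|}<\infty,\]
it has finite entropy by~(\ref{eq:levels}). So $\Lambda$ is Shannon orbit equivalent to $\bbZ$.

\vspace{7pt}

\emph{Step 2.}\quad We next use the construction of orbit equivalences between wreath products from~\cite{DKLT22}. Let $Y:=\{0,1\}^{\bbN}$ with its uniform product measure. Let $L$ act by coordinatewise addition, and let $R$ be the dyadic odometer. Off a countable set these two free actions have the same orbits, so we may write $l+y=R^{b(l,y)}y$. Each function $b(l,\cdot)$ takes finitely many values. In the other direction, $Ry=y+e_1+\dots+e_k$ with probability $2^{-k}$, so this cocycle also has finite entropy.

Let $X:=Y\times\{0,1\}^{\bbZ}$, again with the uniform product measure. Define
\[t(y,\omega):=\big(Ry,(\omega_{n+1})_{n\in\bbZ}\big),\]
and let $f$ be the involution which changes the coordinate $\omega_0$. Let $L$ act on $X$ by $l(y,\omega):=t^{b(l,y)}(y,\omega)$. All of these transformations preserve the measure.

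The transformation $t^{-n}ft^n$ changes only $\omega_n$, and $l^{-1}fl$ changes only $\omega_{b(l,y)}$. So $t$ and $f$ generate an action of $(\bbZ/2)\wr\bbZ$, while $L$ and $f$ generate an action of $\Lambda$. For almost every $y$, the map $b(\cdot,y):L\to\bbZ$ is a bijection. It follows that the two actions have the same orbits. They are both free, since a non-identity element either moves $y$ or changes a nonempty finite set of coordinates of $\omega$.

The two cocycles are constant at the generator $f$. At $t$ and at the elements of $L$, they are the cocycles already considered on $Y$. So they have finite entropy, and $\Lambda$ is Shannon orbit equivalent to $(\bbZ/2)\wr\bbZ$.

\vspace{7pt}

\emph{Step 3.}\quad The lamplighter group has exponential growth. By Theorem A it is not Shannon orbit equivalent to $\bbZ$.
\end{proof}

\section{Further questions}

Among infinite finitely generated groups, only groups of intermediate growth are left undecided by Theorems A and C.

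\begin{ques}
Is the first Grigorchuk group Shannon orbit equivalent to $\bbZ$? Is any group of intermediate growth?
\end{ques}

The intermediate group in Theorem E is not finitely generated.

\begin{ques}
Is Shannon orbit equivalence transitive among finitely generated amenable groups? If countable intermediate groups are allowed, is every infinite amenable group joined to $\bbZ$ by a finite chain of Shannon orbit equivalences?
\end{ques}

\end{document}
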